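\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,enumerate,palatino}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}[thm]{Theorem A}
\newtheorem{thmB}[thm]{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{para}[thm]{}

\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Lie}{\mathsf{Lie}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
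\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\subsec}[1]{\begin{center}\textbf{#1}\end{center}\nopagebreak}

\title{Lie algebras with isomorphic enveloping algebras in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field of characteristic zero, we construct infinitely many pairwise non-isomorphic finitely presented Lie algebras whose universal enveloping algebras are isomorphic as associative algebras. This answers a question of Bergman, and shows that the homotopy completions cannot be removed from a theorem of Campos, Petersen, Robert-Nicoud and Wierstra. In the positive direction, we prove that every finite-dimensional solvable Lie algebra in characteristic zero is determined by its universal enveloping algebra, extending their result for finite-dimensional nilpotent Lie algebras.
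\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{para}
Suppose that two Lie algebras $\g$ and $\h$ over a field of characteristic zero have universal enveloping algebras which are isomorphic as associative algebras. Must $\g$ and $\h$ be isomorphic? This is the \emph{isomorphism problem for enveloping algebras}, which goes back to Bergman \cite[p.~187]{bergman}. Campos, Petersen, Robert-Nicoud and Wierstra \cite[Theorem B]{cprw} showed that the answer is yes after a completion: if $\g$ and $\h$ are dg Lie algebras with quasi-isomorphic enveloping algebras, then their homotopy completions along the lower central series are quasi-isomorphic. In particular, a nilpotent Lie algebra is determined by its enveloping algebra. They left open whether the completion is needed. Our first theorem shows that it is, even for Lie algebras concentrated in degree zero.
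\end{para}

\begin{thmA}
Let $\K$ be a field of characteristic zero. There are finitely presented Lie algebras $\g_\lambda$ over $\K$, indexed by $\lambda\in\K$, such that:
\begin{enumerate}[(i)]
\item $U\g_\lambda\cong U\g_\mu$ as associative $\K$-algebras, for all $\lambda$ and $\mu$;
\item $\g_\lambda\not\cong\g_\mu$ whenever $\lambda^8\neq\mu^8$.
\end{enumerate}
\end{thmA}

\begin{para}
The examples are explicit; a presentation on twelve generators is given in \S\ref{presentation}. The pair $\g_0,\g_1$ is defined over $\mathbf Q$, and remains a counterexample over every extension field. Over $\mathbf C$ we get uncountably many Lie algebras sharing a single enveloping algebra.
\end{para}

\begin{para}
Theorem A has a Koszul dual form. By \cite[Theorem A]{cprw}, commutative dg algebras which are quasi-isomorphic as associative dg algebras are also quasi-isomorphic as commutative ones. The last remark of \cite[\S4]{cprw} raises the corresponding question for conilpotent coalgebras, where a \emph{weak equivalence} is a morphism whose cobar construction is a quasi-isomorphism. It is explained there that this is equivalent to the isomorphism problem for dg Lie algebras, by way of Chevalley--Eilenberg chains. We therefore obtain the following.
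\end{para}

\begin{cor}
Over any field of characteristic zero, there exist conilpotent cocommutative dg coalgebras which are weakly equivalent as coassociative coalgebras but not as cocommutative coalgebras.
\end{cor}

\begin{para}
It is then natural to ask how far beyond the nilpotent case a positive answer persists. Completion along the lower central series is of limited help here: it already identifies the nonabelian two-dimensional Lie algebra with the one-dimensional one. Our second theorem treats all solvable Lie algebras of finite dimension.
\end{para}

\begin{thmB}
Let $\g$ be a finite-dimensional solvable Lie algebra over a field of characteristic zero, and let $\h$ be any Lie algebra over the same field. If $U\g\cong U\h$ as associative algebras, then $\g\cong\h$.
\end{thmB}

\begin{cor}\label{quotient}
In characteristic zero, the largest solvable quotient of a finite-dimensional Lie algebra $\g$ is determined up to isomorphism by the associative algebra $U\g$.
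\end{cor}

\begin{para}
Let us compare these results with earlier work. In characteristic zero, the problem has a positive answer in dimension at most three \cite{malcolmson,ckl}. Vilca Rodr\'iguez, Schneider and Usefi \cite{vsu} settled it for solvable Lie algebras of dimension at most four, and for metabelian Lie algebras whose derived subalgebra has codimension one. They also asked whether a solvable counterexample exists. Theorem B rules this out in finite dimension, and in particular answers Problem 4 of Usefi's survey \cite{usefi}, on metabelian Lie algebras. Tikaradze \cite{tik1,tik2} obtained positive results over $\mathbf C$ by reduction modulo large primes, under hypotheses which hold for semisimple and for Frobenius Lie algebras.
\end{para}

\begin{para}
In positive characteristic, counterexamples have long been known \cite{ru,su}, and Garc\'ia-Mart\'inez \cite{gm} has recently found counterexamples for restricted enveloping algebras. Those constructions depend on the characteristic. We are not aware of any earlier counterexample in characteristic zero.
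\end{para}

\begin{para}
Our Lie algebras $\g_\lambda$ are infinite-dimensional, and we do not settle the problem for finite-dimensional Lie algebras which are not solvable. Nor do we decide whether a non-free Lie algebra in characteristic zero can have a free enveloping algebra \cite[Problem 1]{usefi}.
\end{para}

\subsec{Outline of the arguments and structure of the paper}

\begin{para}
For Theorem A we attach a Lie algebra $\g_Q$ to each symmetric $2\times2$ matrix $Q$ over a polynomial ring $\K[c]$. The Lie algebra remembers $Q$ up to congruence over $\K[c]$, up to a scalar and an automorphism of $\K[c]$. Its enveloping algebra, on the other hand, depends only on the congruence class of $Q$ over a larger noncommutative ring with involution $\Lambda$. The reason is that the construction involves a module over a Lie algebra, and the associated \emph{bimodule} has more endomorphisms than the module does. We construct these endomorphisms in Section \ref{sec:bimod}.
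\end{para}

\begin{para}
In Section \ref{sec:forms} we find forms which are inequivalent over $\K[c]$ and congruent over $\Lambda$. The orthogonal group of a hyperbolic plane over $\K[c]$ consists of constant matrices, so it does not contain the exponentials of its infinitesimal symmetries. Over $\Lambda$, the element $1$ is a sum of products of skew elements, and this lets us approximate such exponentials by products of elementary unitary matrices. Section \ref{sec:A} contains the proof of Theorem A.

Some of these ideas have precedents. Changing a Lie relator by an automorphism of the enveloping algebra also underlies the characteristic $p$ example of \cite[Theorem 28.10]{mz}; see \cite{usefi}. Using a commutation relation to remove an obstruction present over a commutative ring is in the spirit of Stafford's work on Weyl algebras \cite{stafford}, and products of skew elements are a classical theme of Herstein \cite{herstein}.
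\end{para}

\begin{para}
The proof of Theorem B is independent of Sections \ref{sec:bimod}--\ref{sec:A}. In Section \ref{sec:def} we show that a \emph{unipotent} isomorphism between enveloping algebras can be corrected to an isomorphism of Lie algebras. This is an elementary version of the retraction argument of \cite[\S\S1--2]{cprw}, to which the idea is due; it applies to filtrations other than the lower central series. The new point, in Section \ref{sec:B}, is that for solvable Lie algebras every augmented isomorphism is unipotent with respect to the filtration defined by the nilradical. Our use of the associated graded algebra follows Riley--Usefi \cite{ru}.
\end{para}

\subsec{Notation and conventions}

\begin{para}
Throughout, $\K$ is a field of characteristic zero, and associative algebras are unital. We write $\Lie(V)$ for the free Lie algebra on a vector space $V$, and $L^j\n$ for the lower central series of $\n$, with $L^1\n=\n$. The action on a module $M$ over a Lie algebra $\fa$ is denoted by a dot, and $M_\fa=M/\fa\cdot M$ is the space of coinvariants. A $U\fa$-bimodule $N$ is regarded as an $\fa$-module through the commutator. In this case $N_\fa=N/[U\fa,N]$, since $[ab,n]=[a,bn]+[b,na]$.
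\end{para}

\section{Some bimodule endomorphisms}\label{sec:bimod}

\begin{para}
In this section we construct a module with a bilinear form, together with a ring $\Lambda$ which acts on the associated bimodule compatibly with the form. Let $\fa$ be the five-dimensional Lie algebra with basis $t,z,d,x,y$ and nonzero brackets
\[
[t,z]=z,\qquad [d,x]=x,\qquad [d,y]=-y.
\]
Put $A=U\fa$, and let $c=xy$, a central element of $A$. We make $M=\K[z^{\pm1},x,y]$ into an $\fa$-module by letting $z,x,y$ act by multiplication, and $t,d$ by the operators
\[
t=z\partial_z+z^{-1},\qquad d=x\partial_x-y\partial_y-\tfrac12 .
\]
We denote the element $1\in M$ by $v$.
\end{para}

\begin{lem}\label{module}
The module $M$ has the following properties.
\begin{enumerate}[(i)]
\item It is generated by $v$, whose annihilator is the left ideal generated by $zt-1$ and $d+\frac12$.
\item $\End_\fa(M)=\K[c]$.
\item The actions of $c$ through the two factors agree on $(M\otimes M)_\fa$, and make it a free $\K[c]$-module of rank one, generated by the class of $(x\cdot v)\otimes v$. This is also the class of $-v\otimes(x\cdot v)$.
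\end{enumerate}
\end{lem}

\begin{proof}
(i) Both elements kill $v$. For $i,j\geq1$ we have $z^it^j=z^{i-1}(t-1)^{j-1}zt$. Hence the quotient of $A$ by the left ideal is spanned by the monomials $x^ay^bz^i$ with $i\geq0$ and $x^ay^bt^j$ with $j\geq1$. These map to a basis of $M$, since $t^j\cdot v$ is a monic polynomial of degree $j$ in $z^{-1}$.

(ii) An endomorphism commuting with $z,x,y$ is multiplication by an element $m\in M$. It commutes with $t$ and $d$ if and only if $z\partial_zm=0$ and $(x\partial_x-y\partial_y)m=0$, that is, $m\in\K[c]$.

(iii) The map $m\otimes m'\mapsto m(z,x,y)\,m'(-z,-x,-y)$ identifies the coinvariants of $M\otimes M$ under $z,x,y$ with $\K[z^{\pm1},x,y]$. On this space $t$ acts by $z\partial_z$, and $d$ by $x\partial_x-y\partial_y-1$. Both operators are diagonal in the basis of monomials, and the monomials killed by both are the $c^ix$. All the assertions follow.
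\end{proof}

\begin{para}
Let $B=M\otimes A$ be the $A$-bimodule in which $A$ acts on the right by multiplication, and $\xi\in\fa$ acts on the left by $\xi\otimes1+1\otimes\xi$. We identify $M$ with $M\otimes1$ and write the bimodule structure by juxtaposition, so that $\xi\cdot m=\xi m-m\xi$ for $m\in M$.

The algebra $\End_\K(M)\otimes A$ acts on $B$, its second factor by left multiplication. An element of this algebra is a bimodule endomorphism as soon as it commutes with all the $\xi\otimes1+1\otimes\xi$.
\end{para}

\begin{defn}
Let
\[
\Lambda=\K[c]\otimes\K\langle s,p\rangle\big/\big(ps-sp-\tfrac12(1-s^2)\big).
\]
We give it the $\K[c]$-linear anti-involution $\dagger$ defined by $s^\dagger=-s$ and $p^\dagger=p$. This respects the relation. An element $b$ is \emph{skew} if $b^\dagger=-b$.
\end{defn}

\begin{lem}
The algebra $\Lambda$ acts on $B$ by bimodule endomorphisms, through
\[
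c\mapsto c\otimes1,\qquad s\mapsto1+2z^{-1}\otimes z,\qquad p\mapsto z^{-1}t\otimes z-1\otimes t .
\]
\end{lem}

\begin{proof}
The only commutation with an element $\xi\otimes1+1\otimes\xi$ which is not immediate is
\[
[p,z\otimes1+1\otimes z]=z^{-1}[t,z]\otimes z-1\otimes[t,z]=0.
\]
The operator $c\otimes1$ commutes with $s$ and $p$. Finally, for $\zeta=z^{-1}\otimes z$ we have $[p,\zeta]=-\zeta^2-\zeta$, so that $[p,s]=-2\zeta^2-2\zeta=\frac12(1-s^2)$.
\end{proof}

\begin{para}
We write $f(\beta)$ for the action of $f\in\Lambda$ on $\beta\in B$, and $\langle\beta,\beta'\rangle$ for the class of $\beta\otimes\beta'$ in $(B\otimes_AB)_\fa$. The next proposition says that $\dagger$ behaves as an adjoint for this pairing.
\end{para}

\begin{prop}\label{adjoint}
For all $f,g\in\Lambda$ and $m,m'\in M$ we have $\langle f(m),g(m')\rangle=\langle fg^\dagger(m),m'\rangle$.
\end{prop}

\begin{proof}
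We first check that
\begin{equation}\label{eq:adj}
\langle e(m),m'\rangle=\langle m,e^\dagger(m')\rangle\qquad\text{for }e\in\{c,s,p\}.
\end{equation}
For $e=c$ this follows from Lemma \ref{module}(iii), since $M\otimes M\to B\otimes_AB$ is $\fa$-linear. For the other two generators, put $n=z^{-1}\cdot m$ and $n'=z^{-1}\cdot m'$. Using the identity $(t+1)z^{-1}=z^{-1}t$ of operators on $M$, we find that in $B$
\[
m=zn-nz,\qquad s(m)=zn+nz,\qquad p(m)=tnz-znt,
\]
and likewise for $m'$. For $a,b\in A$ write $(a\,|\,b)=\langle na,n'b\rangle$. Then $\langle a'n,an'b\rangle=(a\,|\,ba')$, and expanding gives
\begin{align*}
\langle s(m),m'\rangle&=(z^2\,|\,1)-(1\,|\,z^2)=-\langle m,s(m')\rangle,\\
\langle p(m),m'\rangle&=(z^2\,|\,t)-(z\,|\,zt)-(tz\,|\,z)+(t\,|\,z^2),\\
\langle m,p(m')\rangle&=(z^2\,|\,t)-(z\,|\,tz)-(zt\,|\,z)+(t\,|\,z^2).
\end{align*}
The last two expressions differ by $(z\,|\,[t,z])-([t,z]\,|\,z)=0$. This proves \eqref{eq:adj}.

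Since $f$ and $g$ are bimodule endomorphisms, $f\otimes g$ acts on $(B\otimes_AB)_\fa$. Applying it to \eqref{eq:adj} gives $\langle fe(m),m'_g\rangle=\langle f(m),ge^\dagger(m')\rangle$, where $m'_g=g(m')$, for each generator $e$. The proposition follows by induction on the length of $g$ as a word in the generators.
\end{proof}

\section{A congruence of quadratic forms}\label{sec:forms}

\begin{para}
We now compare congruence over $\Lambda$ with congruence over $\K[c]$, for the matrices
\[
Q(u)=\begin{pmatrix}2u&c^6\\c^6&0\end{pmatrix},\qquad u\in\K[c].
\]
For a matrix $G$ over $\Lambda$, let $G^*$ be the matrix with entries $(G^*)_{ij}=G_{ji}^\dagger$. Over $\K[c]$ this is the transpose.
\end{para}

\begin{lem}\label{one}
There are skew elements $b_i,b_i'\in\Lambda$, for $i=1,2,3$, with $\sum_ib_ib_i'=\sum_ib_i'b_i=1$.
\end{lem}

\begin{proof}
The elements $s$, $s^3$, $psp$ and $ps+sp$ are skew, and
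\[
s(8psp+2s-s^3)+(8psp)s-4(ps+sp)^2=4(ps-sp)^2+2s^2-s^4=(1-s^2)^2+2s^2-s^4=1.
\]
This gives the first equality. The second follows by applying $\dagger$.
\end{proof}

\begin{prop}\label{congruent}
If $u\equiv1\pmod{c^4}$, then $GQ(1)G^*=Q(u)$ for some $G\in\GL_2(\Lambda)$.
\end{prop}

\begin{proof}
Write $u=1+2c^4h$ with $h\in\K[c]$, and put
\[
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad E_+(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad E_-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.
\]
When $a$ and $b$ are skew, $E_+(a)$ and $E_-(b)$ lie in the group of invertible matrices $\gamma$ with $\gamma J\gamma^*=J$. So does their commutator
\[
E_+(a)E_-(b)E_+(-a)E_-(-b)=\begin{pmatrix}1+ab+abab&-aba\\bab&1-ba\end{pmatrix}.
\]
Take $a=c^2hb_i$ and $b=c^2b_i'$, and let $\gamma$ be the product of the three resulting commutators. Then $\gamma J\gamma^*=J$. By Lemma \ref{one},
\[
\gamma\equiv\diag(\alpha,\delta),\qquad\gamma^{-1}\equiv\diag(\delta,\alpha)\pmod{c^6},
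\]
where $\alpha=1+c^4h$ and $\delta=1-c^4h$. Note that $u\delta\equiv\alpha\pmod{c^6}$.

Now $Q(u)=P_uJP_u^*$, where $P_u=\left(\begin{smallmatrix}1&u\\0&c^6\end{smallmatrix}\right)$. Since $\Lambda$ is free over $\K[c]$, it embeds in $\Lambda[c^{-1}]$. Over this ring the matrix $G=P_u\gamma P_1^{-1}$ is invertible and satisfies $GQ(1)G^*=Q(u)$. It remains to see that $G$ and $G^{-1}$ have entries in $\Lambda$. Since $c^6P_1^{-1}$ and $c^6P_u^{-1}$ do, this depends only on $\gamma^{\pm1}$ modulo $c^6$. It therefore follows from
\begin{align*}
P_u\diag(\alpha,\delta)P_1^{-1}&=\begin{pmatrix}\alpha&c^{-6}(u\delta-\alpha)\\0&\delta\end{pmatrix},\\
P_1\diag(\delta,\alpha)P_u^{-1}&=\begin{pmatrix}\delta&c^{-6}(\alpha-u\delta)\\0&\alpha\end{pmatrix}.\qedhere
\end{align*}
\end{proof}

\begin{para}
For $\lambda\in\K$, put $u_\lambda=1+c^4+\lambda c^5$ and $Q_\lambda=Q(u_\lambda)$. By Proposition \ref{congruent}, the matrices $Q_\lambda$ are all congruent over $\Lambda$. The situation over $\K[c]$ is quite different.
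\end{para}

\begin{prop}\label{incongruent}
Suppose that $G\,\sigma(Q_\lambda)\,G^*=\nu Q_\mu$, where $G\in\GL_2(\K[c])$, $\nu\in\K$, and $\sigma$ is a $\K$-algebra automorphism of $\K[c]$. Then $\lambda^8=\mu^8$.
\end{prop}

\begin{proof}
Taking determinants shows that $\nu\neq0$ and that $\sigma(c)=\kappa c$ for some $\kappa\in\K^\times$. The quadratic forms of $\sigma(Q_\lambda)$ and $Q_\mu$ are
\[
2X\big(\sigma(u_\lambda)X+\kappa^6c^6Y\big)\qquad\text{and}\qquad2X\big(u_\mu X+c^6Y\big).
\]
Each is a product of two linear forms with coprime coefficients. Modulo $c^6$, the second factor is a unit multiple of the first, the unit being $\sigma(u_\lambda)$ and $u_\mu$, respectively. By unique factorization in $\K[c,X,Y]$, the change of variables $G$ matches the two pairs of factors, up to order and nonzero scalars. So $\sigma(u_\lambda)$ is congruent modulo $c^6$ to a scalar multiple of $u_\mu^{\pm1}$. The scalar is $1$, as one sees from the constant terms. Thus
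\[
\kappa^4c^4+\kappa^5\lambda c^5=\pm(c^4+\mu c^5),
\]
which gives $\kappa^8=1$ and $\mu=\kappa\lambda$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\begin{para}
Let $V=M\oplus M$, with generators $v_1,v_2$, and let $W$ be the free $A$-module on $w_1,\dots,w_5$. Write $\xi_1,\dots,\xi_5$ for the basis $t,z,d,x,y$ of $\fa$. The semidirect product
\[
\ff=\fa\ltimes\Lie(V\oplus W)
\]
is the free product of $\fa\ltimes\Lie(V)$ with the free Lie algebra on the $w_k$, as both have the same universal property.
\end{para}

\begin{defn}
For a symmetric matrix $Q\in\Mat_2(\K[c])$, put
\[
r_Q=\sum_{i,j}[(Q_{ij}x)\cdot v_i,v_j]\in\Lie(V),\qquad\rho=\sum_k[\xi_k,w_k]\in W.
\]
Let $\g_Q$ be the quotient of $\ff$ by the ideal generated by $r_Q+\rho$. We set $\g_\lambda=\g_{Q_\lambda}$.
\end{defn}

\begin{para}\label{presentation}
By Lemma \ref{module}(i), the Lie algebra $\g_\lambda$ has generators $t,z,d,x,y,v_1,v_2,w_1,\dots,w_5$. Its defining relations are the multiplication table of $\fa$, the relations $[z,[t,v_i]]=v_i$ and $[d,v_i]=-\frac12v_i$ for $i=1,2$, and
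\[
2\big[(1+C^4+\lambda C^5)[x,v_1],v_1\big]+\big[C^6[x,v_1],v_2\big]+\big[C^6[x,v_2],v_1\big]+\sum_k[\xi_k,w_k]=0,
\]
where $C=\ad x\circ\ad y$. In particular, it is finitely presented.
\end{para}

\begin{para}\label{class}
Lemma \ref{module}(iii) identifies $(V\otimes V)_\fa$ with $\Mat_2(\K[c])$, a matrix $H$ corresponding to the class of $\sum(H_{ij}x)\cdot v_i\otimes v_j$. By the last assertion of that lemma and the symmetry of $Q$, the class of $r_Q\in[V,V]\subseteq V\otimes V$ is $2Q$.
\end{para}

\subsec{The enveloping algebras}

\begin{prop}\label{sameU}
Let $Q,Q'\in\Mat_2(\K[c])$ be symmetric. If $GQG^*=Q'$ for some $G\in\GL_2(\Lambda)$, then $U\g_Q\cong U\g_{Q'}$.
\end{prop}

\begin{proof}
The enveloping algebra $T$ of $\fa\ltimes\Lie(V)$ is the smash product of the tensor algebra of $V$ with $A$. In other words, it is the tensor algebra over $A$ of the bimodule $B\oplus B$. The matrix $G$ defines an automorphism of this bimodule, and hence an automorphism $\Phi$ of $T$ fixing $A$.

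The coinvariants of the quadratic part of $T$ are a sum of four copies of $(B\otimes_AB)_\fa$, which we index by pairs $(i,j)$. By \S\ref{class}, the class of $r_Q$ has components $2\langle Q_{ij}(x\cdot v),v\rangle$. By Proposition \ref{adjoint}, the $(k,l)$-component of the class of $\Phi(r_Q)$ is
\[
2\sum_{i,j}\langle G_{ki}Q_{ij}(x\cdot v),G_{lj}(v)\rangle=2\sum_{i,j}\langle G_{ki}Q_{ij}G_{lj}^\dagger(x\cdot v),v\rangle=2\langle Q'_{kl}(x\cdot v),v\rangle.
\]
So $\Phi(r_Q)$ and $r_{Q'}$ have the same class. This means that there are $\omega_1,\dots,\omega_5\in T$ with
\[
\Phi(r_Q)=r_{Q'}+\sum_k[\xi_k,\omega_k].
\]
The algebra $U\ff$ is obtained from $T$ by freely adjoining the $w_k$. We may thus extend $\Phi$ to an automorphism of $U\ff$ by setting $\Phi(w_k)=w_k-\omega_k$. Then $\Phi(r_Q+\rho)=r_{Q'}+\rho$. Since $U\g_Q$ is the quotient of $U\ff$ by the two-sided ideal generated by $r_Q+\rho$, and likewise for $Q'$, we are done.
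\end{proof}

\subsec{The Lie algebras}

\begin{para}\label{free}
To recover $Q$ from $\g_Q$ we first locate $\fa$ inside it. Give $\fa$, $V$ and $W$ degrees $0$, $1$ and $2$. The relator is homogeneous, so $\g_Q=\fa\ltimes\n$ is graded, where $\n$ is the part of positive degree. It is the quotient of $\Lie(V\oplus W)$ by the ideal generated by the subspace $A\cdot(r_Q+\rho)$.

The map $a\mapsto a\cdot\rho$ is injective, since $A$ is a domain. Choose a linear complement $W'$ of $A\cdot\rho$ in $W$. The endomorphism of $\Lie(V\oplus W)$ which fixes $V\oplus W'$ and sends $a\cdot\rho$ to $a\cdot(r_Q+\rho)$ is invertible, because $a\cdot r_Q\in\Lie(V)$. Hence $\n$ is the free Lie algebra on $V\oplus W'$. As an $\fa$-module,
\[
\n/[\n,\n]=V\oplus D,\qquad\text{where }D=W/A\cdot\rho,
\]
and the associated graded of the lower central series of $\n$ is $\Lie(V\oplus D)$.
\end{para}

\begin{lem}\label{torsionfree}
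Let $\xi$ be a nonzero element of $\fa$. Then $D$ is a torsion-free $\K[\xi]$-module. If moreover $\xi$ lies in the span $\fm$ of $z,x,y$, then $\ad\xi$ is injective on $\n$.
\end{lem}

\begin{proof}
Suppose that $f(\xi)\cdot w=a\cdot\rho$, with $w\in W$, $a\in A$, and $f$ a nonzero polynomial. Comparing the coefficients of the $w_k$ shows that $a\eta\in f(\xi)A$ for all $\eta\in\fa$. Choose an ordered basis of $\fa$ beginning with $\xi$, and let $\eta$ be its last element. Then $A$ is a free left $\K[\xi]$-module on the ordered monomials in the other four basis elements. Right multiplication by $\eta$ maps this set of monomials injectively to itself. So $a=f(\xi)a'$ for some $a'\in A$, and $w=a'\cdot\rho$. This proves the first claim.

If $\xi\in\fm$, then $V$ is torsion-free over $\K[\xi]$ as well. A tensor product of torsion-free $\K[\xi]$-modules is torsion-free for the diagonal action: one reduces to finitely generated, hence free, modules, and $\K[X,Y]$ is torsion-free over $\K[X+Y]$. Thus $\xi$ acts injectively on $\Lie(V\oplus D)$, which lies in the positive tensor powers of $V\oplus D$. As $\n$ is residually nilpotent, $\xi$ acts injectively on $\n$.
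\end{proof}

\begin{lem}\label{unique}
The only five-dimensional subalgebra of $\g_Q$ is $\fa$.
\end{lem}

\begin{proof}
Let $\fb$ be such a subalgebra. The components of highest degree of its elements span a graded subalgebra of dimension five, whose part of degree zero is $\fb\cap\fa$. Its part of positive degree is a finite-dimensional subalgebra of $\n$. Subalgebras of free Lie algebras are free, by the Shirshov--Witt theorem, so this part has dimension at most one. If it is a line, then $\fb\cap\fa$ has dimension four, and $\fb\cap\fm$ has dimension at least two. Since $\fb\cap\fm$ preserves the line, some nonzero element of $\fm$ kills it, contrary to Lemma \ref{torsionfree}. Hence $\fb=\fa$.
\end{proof}

\begin{prop}\label{recover}
Let $Q,Q'\in\Mat_2(\K[c])$ be symmetric. If $\g_Q\cong\g_{Q'}$, then $G\,\sigma(Q)\,G^*=\nu Q'$ for some $G\in\GL_2(\K[c])$, some $\nu\in\K$, and some $\K$-algebra automorphism $\sigma$ of $\K[c]$.
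\end{prop}

\begin{proof}
Let $\psi\colon\fa\ltimes\n\to\fa\ltimes\n'$ be an isomorphism from $\g_Q$ to $\g_{Q'}$. By Lemma \ref{unique} it restricts to an automorphism $\alpha$ of $\fa$, which we extend to $A$.

We first arrange that $\psi(\n)=\n'$. Let $\pi\colon\g_{Q'}\to\fa$ be the projection. Since $V=[z,V]$ and $\ad\alpha(z)$ is nilpotent on $\fa$, we have $\pi\psi(V)=0$. Put $a_k=\alpha^{-1}\pi\psi(w_k)$. Applying $\pi\psi$ to the relator gives $\sum[\xi_k,a_k]=0$. The automorphism of $\ff$ which fixes $\fa\ltimes\Lie(V)$ and sends $w_k$ to $w_k-a_k$ therefore descends to $\g_Q$. After precomposing $\psi$ with it we have $\psi(\n)\subseteq\n'$. Equality holds because both ideals have codimension five.

Now $\psi$ induces an $\alpha$-semilinear automorphism of $V\oplus D$. The images of $v_1$ and $v_2$ are killed by $\alpha(d)+\frac12$, so they lie in $V$, by Lemma \ref{torsionfree}. The same holds for $\psi^{-1}$. We obtain an $\alpha$-semilinear automorphism $\theta$ of $V$.

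Next, choose lifts $\tilde v_i,\tilde w_k\in\Lie(V\oplus W)$ of $\psi(v_i)$ and $\psi(w_k)$. The element
\[
\sum_{i,j}[\alpha(Q_{ij}x)\cdot\tilde v_i,\tilde v_j]+\sum_k\alpha(\xi_k)\cdot\tilde w_k
\]
lies in the ideal of $\Lie(V\oplus W)$ generated by $A\cdot(r_{Q'}+\rho)$. Apply the $\fa$-linear map $q\colon\Lie(V\oplus W)\to[V,V]$ which sets $W$ to zero and takes the component of bracket length two. It maps this ideal into $A\cdot r_{Q'}$, so
\[
(\theta\otimes\theta)(r_Q)+\sum_k\alpha(\xi_k)\cdot q(\tilde w_k)\in A\cdot r_{Q'}.
\]
By \S\ref{class}, the automorphism of $(V\otimes V)_\fa=\Mat_2(\K[c])$ induced by $\theta\otimes\theta$ therefore sends $Q$ to a scalar multiple of $Q'$.

It remains to compute this automorphism. Conjugation by $\theta$ is a $\K$-algebra automorphism of $\End_\fa(V)=\Mat_2(\K[c])$. Let $\sigma$ be its restriction to the center. Since $\K[c]$ is a principal ideal domain, any two full systems of matrix units are conjugate under $\GL_2(\K[c])$. Hence there is $G\in\GL_2(\K[c])$ such that $G^{-1}\theta$ commutes with the standard matrix units. Then $\theta=G\circ(\theta_0\oplus\theta_0)$, where $\theta_0$ is an automorphism of $M$ which is $\alpha$-semilinear over $A$ and $\sigma$-semilinear over $\K[c]$. The map $\theta_0\otimes\theta_0$ induces a $\sigma$-semilinear bijection of the free rank one module $(M\otimes M)_\fa$. It must multiply the generator by a nonzero scalar. So $\theta\otimes\theta$ sends $Q$ to a nonzero scalar multiple of $G\,\sigma(Q)\,G^*$, as required.
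\end{proof}

\begin{proof}[Proof of Theorem A]
The Lie algebras $\g_\lambda$ are finitely presented by \S\ref{presentation}. By Propositions \ref{congruent} and \ref{sameU}, each $U\g_\lambda$ is isomorphic to $U\g_{Q(1)}$. If $\g_\lambda\cong\g_\mu$, then $\lambda^8=\mu^8$ by Propositions \ref{recover} and \ref{incongruent}.
\end{proof}

\section{Correcting unipotent isomorphisms}\label{sec:def}

\begin{para}
This section contains the deformation-theoretic step in the proof of Theorem B. Let $\fl=\bigoplus_{j\geq0}\fl_j$ be a finite-dimensional vector space graded by \emph{weight}; the grading introduces no signs. Then $S=\Sym(\fl)$ is graded by total weight, and we put $\widehat S=\prod_jS_j$. A linear or bilinear map has \emph{order} $\geq m$ if it takes arguments of weight at least $j_1$ (and $j_2$) to an element of weight at least $j_1+m$ (respectively $j_1+j_2+m$). A Lie bracket on $\fl$ is \emph{filtered} if it has order $\geq0$.
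\end{para}

\begin{para}\label{pbw}
Given a Lie bracket $b$ on $\fl$, let $\mu_b$ be the product on $S$ transported from $U(\fl,b)$ along the symmetrization isomorphism. We use two standard facts about it.
\begin{enumerate}
\item The product of two monomials is given by a universal formula, as a linear combination of products of iterated brackets in which each variable occurs once. In particular, $\mu_b$ is natural in $(\fl,b)$. If $b$ is filtered, then $\mu_b$ has order $\geq0$ and extends to $\widehat S$. If $b$ and $b'$ are filtered and $b'-b$ has order $\geq m$, then so does $\mu_{b'}-\mu_b$.
\item Symmetrization is an isomorphism of modules for the adjoint action. Hence the projection $\pi\colon\widehat S\to\Sym^1(\fl)=\fl$, which preserves weights, satisfies
\[
\pi\big(\mu_b(w,\xi)-\mu_b(\xi,w)\big)=b(\pi w,\xi)\qquad\text{for }w\in\widehat S,\ \xi\in\fl .
\]
\end{enumerate}
\end{para}

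\begin{prop}\label{unipotent}
Let $b$ and $b'$ be filtered Lie brackets on $\fl$. Suppose that there is an algebra isomorphism $\varphi\colon(S,\mu_b)\to(S,\mu_{b'})$ such that $\varphi-\mathrm{id}$ has order $\geq1$. Then $(\fl,b)\cong(\fl,b')$.
\end{prop}

\begin{proof}
Suppose that $b'-b$ has order $\geq m$, as is the case for $m=0$. We will replace $b$ by an isomorphic bracket which still satisfies the hypothesis, and which agrees with $b'$ modulo order $m+1$. This suffices, since a bilinear map on $\fl$ of large enough order is zero.

The series $N=\log\varphi$ converges to an operator of order $\geq1$ on $\widehat S$. It acts on bilinear maps by
\[
(N*\mu)(w,w')=N\mu(w,w')-\mu(Nw,w')-\mu(w,Nw'),
\]
and this action raises the order by at least one. Since $\varphi=\exp N$ carries $\mu_b$ to $\mu_{b'}$,
\[
\mu_{b'}-\mu_b=\Big(1+\tfrac1{2!}(N*)+\tfrac1{3!}(N*)^2+\cdots\Big)(N*\mu_b).
\]
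The left-hand side has order $\geq m$ by \S\ref{pbw}(1). The operator in parentheses is the identity plus an operator which raises the order. Hence $N*\mu_b$ has order $\geq m$, and is congruent to $\mu_{b'}-\mu_b$ modulo order $m+1$.

Restrict this congruence to $\fl\times\fl$, antisymmetrize, and apply $\pi$. By \S\ref{pbw}(2), the result is
\[
\delta*b\equiv b'-b\pmod{\text{order }m+1},\qquad\text{where }\delta=\pi\circ N|_\fl .
\]
The endomorphism $\delta$ of $\fl$ has order $\geq1$, and $\delta*b$ has order $\geq m$. Let $b''$ be the bracket obtained by transporting $b$ along $\exp\delta$. It is filtered, and $b''\equiv b+\delta*b\equiv b'$ modulo order $m+1$. Finally, $\varphi\circ\Sym(\exp\delta)^{-1}$ is an isomorphism $(S,\mu_{b''})\to(S,\mu_{b'})$ which differs from the identity by a map of order $\geq1$.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

\begin{para}\label{setup}
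Let $\g$ be finite-dimensional and solvable, and suppose that $U\g\cong U\h$. Then $\h$ is finite-dimensional, since the dimension of a Lie algebra is the Gelfand--Kirillov dimension of its enveloping algebra. It is also solvable: over an algebraic closure of $\K$, solvability is equivalent to all finite-dimensional simple modules being one-dimensional.

Any character $\chi$ of $U\g$ gives an automorphism $\xi\mapsto\xi+\chi(\xi)$ of $U\g$, so we may assume that the isomorphism preserves augmentations (see \cite[Lemma 2.1]{ru}). From now on we identify $U\g$ and $U\h$ with one augmented algebra $U$, which contains both $\g$ and $\h$.
\end{para}

\begin{para}\label{filtration}
Let $\n$ be the nilradical of $\g$. Since $\g$ is solvable, $\n$ contains $[\g,\g]$ and consists of the $\xi\in\g$ with $\ad\xi$ nilpotent. Its formation commutes with extension of scalars \cite[Chapter I, \S5]{bourbaki}. Put $I=\n U=U\n$, and let
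\[
\fl=\g/\n\ \oplus\ \bigoplus_{j\geq1}L^j\n/L^{j+1}\n,
\]
with $\g/\n$ in weight zero and $L^j\n/L^{j+1}\n$ in weight $j$. A splitting $\iota\colon\fl\to\g$ of the filtration $\g\supseteq L^1\n\supseteq L^2\n\supseteq\cdots$ gives a filtered bracket on $\fl$, and a symmetrization isomorphism $e\colon S\to U$.

We claim that $e(S_{\geq j})=I^j$. Indeed, the subspaces $e(S_{\geq j})$ form a multiplicative filtration by \S\ref{pbw}(1), and $e(S_{\geq1})$ contains $\n$; so $I^j\subseteq e(S_{\geq j})$. The other inclusion follows from $L^i\n\subseteq I^i$.

In particular $\bigcap_jI^j=0$, and $\fl$ embeds in $\Gr_IU=\bigoplus_jI^j/I^{j+1}$. Its image is the graded Lie subalgebra generated by $(\g+I)/I$ and $(\n+I^2)/I^2$. We define $\n'$ and $I'$ in the same way, starting from $\h$.
\end{para}

\begin{prop}\label{linear}
We have $I=I'$, $\ \n+I^2=\n'+I^2$, and $\g+I=\h+I$.
\end{prop}

\begin{proof}
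These equalities can be checked after extending scalars, so we assume that $\K$ is algebraically closed. The abelian Lie algebra $\ft=\g/\n$ acts on $E=\n/[\n,\n]$, and the weights of this action span $\ft^*$. To see this, suppose that $\xi\in\g$ is killed by all the weights. Then $\ad\xi$ is nilpotent on $E$, hence on each $L^j\n/L^{j+1}\n$, hence on $\g$. So $\xi\in\n$.

Let $\overline U=U(\g/[\n,\n])$, the quotient of $U$ by the ideal $[\n,\n]U\subseteq I^2$. Ordered monomials in lifts of a basis of $\ft$ identify $\overline U$ with $\Sym(E)\otimes\Sym(\ft)$, as a left $\Sym(E)$-module. For a weight $\alpha$, let $\tau_\alpha$ be the automorphism $\xi\mapsto\xi+\alpha(\xi)$ of $\overline U$. Under this identification it is translation by $\alpha$ on the algebra $\Sym(\ft)$ of polynomial functions on $\ft^*$. Choose an eigenvector $v\in E$ of weight $\alpha$. Then $uv=v\tau_\alpha(u)$ for all $u\in\overline U$, as one checks on generators. Thus
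\begin{equation}\label{eq:normal}
[u,v]=v\big(\tau_\alpha(u)-u\big).
\end{equation}

Let $u$ be the image in $\overline U$ of an element of $\n'$. Elements of $\n'$ act nilpotently on $\h$, which generates $U$, so the derivation $\partial=\ad u$ of $\overline U$ is locally nilpotent. By \eqref{eq:normal} we have $\partial v=vw$, where $w=\tau_\alpha(u)-u$. Suppose that $w\neq0$, and let $i$ and $j$ be maximal with $\partial^iv\neq0$ and $\partial^jw\neq0$. Then
\[
0=\partial^{i+j+1}v=\partial^{i+j}(vw)=\tbinom{i+j}{i}(\partial^iv)(\partial^jw).
\]
This is impossible, since $\overline U$ is a domain of characteristic zero. So $u$ is fixed by every $\tau_\alpha$. A polynomial which is invariant under translation by a spanning set of vectors is constant, and it follows that $u\in\Sym(E)$. Moreover $u$ has no constant term, because the augmentations agree.

We have shown that $\n'\subseteq\n+I^2$, and in particular that $I'\subseteq I$. By symmetry $I=I'$ and $\n+I^2=\n'+I^2$.

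Finally, let $\eta\in\h$, and let $f$ be its image in $U/I=\Sym(\ft)$. The derivation $\ad\eta$ preserves $\n'+I^2=\n+I^2$, so it preserves the subspace $E$ of $I/I^2$. By the Poincar\'e--Birkhoff--Witt theorem, $I/I^2$ is the free right module $E\otimes\Sym(\ft)$. By \eqref{eq:normal}, the class of $[\eta,v]$ in it is $v\otimes(\tau_\alpha f-f)$. Hence $\tau_\alpha f-f$ is constant for each weight $\alpha$. The first partial derivatives of $f$ are then invariant under all the $\tau_\alpha$, and so are constant. Since $f(0)=0$, we get $f\in\ft$. This proves that $\h\subseteq\g+I$, and the reverse inclusion $\g\subseteq\h+I$ holds by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{linear} and \S\ref{filtration}, the Lie algebras $\g$ and $\h$ determine the same filtration of $U$, and the same graded subspace $\fl$ of $\Gr_IU$. Choose splittings $\iota\colon\fl\to\g$ and $\iota'\colon\fl\to\h$. Let $b,b'$ be the resulting filtered brackets on $\fl$, and $e,e'\colon S\to U$ the resulting symmetrization maps.

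For $\xi\in\fl_j$, both $\iota(\xi)$ and $\iota'(\xi)$ represent the element $\xi$ of $I^j/I^{j+1}$. Hence $e$ and $e'$ agree on $S_j$ modulo $I^{j+1}=e'(S_{\geq j+1})$. The algebra isomorphism
\[
(e')^{-1}\circ e\colon(S,\mu_b)\longrightarrow(S,\mu_{b'})
\]
therefore differs from the identity by a map of order $\geq1$. Proposition \ref{unipotent} now gives $\g\cong(\fl,b)\cong(\fl,b')\cong\h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quotient}]
Let $\g^\infty$ be the last term of the derived series of $\g$, and let $J=[\g,\g]U\g$ be the ideal of $U\g$ generated by all commutators. Since $\g^\infty$ is perfect, it lies in every power of $J$. In $U(\g/\g^\infty)$, the image of $J$ is contained in the ideal generated by the nilradical, whose powers intersect in zero by \S\ref{filtration}. Hence
\[
U(\g/\g^\infty)=U\g\Big/\bigcap_kJ^k
\]
depends only on the associative algebra $U\g$, and Theorem B applies.
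\end{proof}

\end{document}
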